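\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,bm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{assumptionA}{Assumption A}

\def\E{{\mathbb E}}
\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\TT{{\mathbb T}}
\def\P{{\mathcal P}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\L{{\mathcal L}}
\def\Q{{\mathcal Q}}
\def\Eq{{\mathcal E}}
\def\Ham{{\mathcal H}}
\def\Gen{{\mathcal H}_*}
\def\ii{{\mathrm i}}

\title[Markov perfect equilibria for mean field games]{Markov perfect equilibria for mean field games with common noise}
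\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper asks whether a mean field game has an equilibrium in which the current population distribution is the only aggregate state variable. We assume no monotonicity, potential structure or short horizon, and the additive common noise is arbitrary, possibly zero. For a dense $G_\delta$ set of smooth, uniformly convex Hamiltonians, we prove that the distribution at a single instant determines the gradient of the value function. As a result, every weak mean field equilibrium, and hence every limit of closed-loop $n$-player equilibria, is driven by one and the same feedback $\alpha(t,X_t,\mu_t)$. For these Hamiltonians we construct Markov perfect equilibria, which are stationary when the horizon is infinite, and thereby global solutions of the master equation in integral form. Genericity cannot be dropped: we exhibit a smooth game with quadratic control cost that has no equilibrium in feedback form.
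\end{abstract}

\maketitle

\section{Introduction}

Suppose that $n$ players steer their states $\bm X^n=(X^{n,1},\ldots,X^{n,n})$ according to
\begin{align}\label{eq:nplayer}
dX^{n,i}_t=\alpha^i(t,\bm X^n_t)\,dt+dW^i_t+\gamma\,dB_t,\qquad \mu^n_t=\frac1n\sum_{k=1}^n\delta_{X^{n,k}_t},
\end{align}
where the common noise $B$ and the private noises $W^i$ are independent Brownian motions in $\R^d$. Player $i$ receives the reward
\[
\E\left[\int_0^Te^{-\rho t}f(t,X^{n,i}_t,\mu^n_t,\alpha^i(t,\bm X^n_t))\,dt+e^{-\rho T}g(X^{n,i}_T,\mu^n_T)\right].
\]
Mean field game (MFG) theory \cite{HMC,LL} replaces $\mu^n$ by a measure flow $\mu$, which a representative player takes as given and which must agree with the conditional law of her optimal state.

Nothing in this game refers to the past, so one expects the limit to be Markovian. The control should have the form $\alpha(t,X_t,\mu_t)$, and $\mu$ should be a Markov process. This expectation underlies the \emph{recursive equilibria} of heterogeneous agent models in macroeconomics \cite{KS}. It also underlies the \emph{master equation} for the value $U(t,x,m)$,
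\begin{align}\label{eq:master}
\begin{split}
&(\partial_t+\mathcal A-\rho)U+H(t,x,m,\nabla_xU)\\
&\qquad+\int_{\R^d}D_mU(t,x,m,y)\cdot D_pH(t,y,m,\nabla_xU(t,y,m))\,m(dy)=0,\qquad U(T,\cdot,\cdot)=g.
\end{split}
\end{align}
Here $H(t,x,m,p)=\sup_a(a\cdot p+f(t,x,m,a))$, and $\mathcal A$ is the linear generator of the pair $(X,\mu)$ when all drifts vanish. Our subject is whether the expectation is justified.

\subsection{The Markov problem}

When equilibria are unique there is no difficulty. The continuation of an equilibrium is again an equilibrium, so it can depend only on the current distribution. This is the situation under the monotonicity conditions that yield classical solutions of \eqref{eq:master} \cite{CDLL,GMMZ}, and for the special common noises that restore uniqueness \cite{Delarue,BCCD}.

The general theory is not Markovian. The existence theorem of Carmona, Delarue and Lacker \cite{CDL} produces \emph{weak} equilibria, in which $\mu$ may carry randomness beyond $B$. Lacker \cite{Lacker} and Lacker and Le Flem \cite{LLF} proved that all limits of closed-loop $n$-player equilibria are weak equilibria; see also Djete \cite{Djete}. The limiting control depends on the whole history of $(\mu,B)$, even if the $n$-player controls are Markovian. Remark 2.13 of \cite{LLF} raises the question of describing the limits by ``fully Markov'' controls $\alpha(t,X_t,\mu_t)$. It also explains why the mimicking theorem of \cite{LSZ} gives no answer: projecting the control changes the law of $(\mu,B)$, and optimality may be lost.

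A stronger demand is a \emph{Markov perfect} equilibrium, meaning a time-consistent choice of one equilibrium for each initial condition. This is what a possibly discontinuous solution of \eqref{eq:master} ought to encode. In a control problem, such a choice is supplied by Krylov's selection theorem \cite{Krylov}, because one optimal continuation can be exchanged for another. In a game, exchanging continuations alters earlier incentives and destroys the equilibrium.

Positive results without uniqueness have therefore relied on structure. Cecchin and Delarue \cite{CD} solve the master equation of \emph{potential} games in a weak sense, through the associated control problem. Mou and Zhang \cite{MZ} treat \emph{order-preserving} games, where the extremal equilibria are time consistent. Lipschitz solutions \cite{BLL} require no structure, but in general exist only for a short time. Graber and M\'esz\'aros \cite{GM} show that, even when \eqref{eq:master} reduces to a scalar conservation law, its entropy solution may correspond to no deterministic equilibrium. What is available for general games is a dynamic programming principle for the \emph{set} of equilibrium values \cite{IZ,AM}.

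Economists have met the same obstacle. The standard remedy, following Duffie, Geanakoplos, Mas-Colell and McLennan \cite{DGMM}, is to add endogenous variables such as continuation values to the state. For the Krusell--Smith model this is done in \cite{Miao,Cao}, while \cite{Proehl} argues by monotonicity. In overlapping generations economies, equilibria on the natural state space can fail to exist \cite{KP}. Citanna and Siconolfi \cite{CS} showed that they exist generically if agents are sufficiently heterogeneous, because the wealth distribution then reveals the added variables. We borrow this overall strategy. Their argument rests on finite-dimensional transversality, and our mechanism is a different one.

\subsection{Summary of main results}

We work with smooth, uniformly convex Hamiltonians that are merely continuous in $m$. The matrix $\gamma$ and the horizon are arbitrary.

Theorem \ref{th:feedback} shows that for a generic Hamiltonian there is a Borel map $\Psi$ such that
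\[
\nabla u_s=\Psi(\mu_s)
\]
in \emph{every} weak equilibrium, at every time $s$ after the initial one. Here $u$ is the value function of the representative player. Thus all weak equilibria are fully Markov, with a common feedback. For generic data, this answers the question of \cite[Remark 2.13]{LLF}, without any change in the law of the limit.

Theorem \ref{th:MPE} shows that the same Hamiltonians admit a Markov perfect equilibrium, which is stationary in the discounted infinite-horizon problem. Its value solves \eqref{eq:master} in integral form, globally in time. To our knowledge, this is the first such existence result that places no structural condition on the interaction.

Theorem \ref{th:example} shows that both statements are false without genericity. The game in question is smooth and has control cost $\frac12|a|^2$. With a one-dimensional common noise, none of its equilibria is fully Markov. Without common noise, it has no Markov perfect equilibrium.

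\subsection{Outline of the paper}

Section \ref{se:main} gives the precise statements and describes the idea behind them. Section \ref{se:estimates} collects estimates for the stochastic MFG system. Theorems \ref{th:feedback}, \ref{th:MPE} and \ref{th:example} are then proved in Sections \ref{se:feedback}, \ref{se:selection} and \ref{se:example}, respectively.

\section{Main results}\label{se:main}

\subsection{Notation}
Let $\P$ be the space of probability measures on $\R^d$ with finite first moment, with the Wasserstein metric $\mathcal W_1$. We write $\langle m,\varphi\rangle=\int\varphi\,dm$ and $\widehat m(\xi)=\int e^{-\ii\xi\cdot x}m(dx)$, and we identify a measure with its density when it has one. The centered Gaussian density with covariance $\tau I$ is $G_\tau$. Spaces of functions on $\R^d$ carry the topology of locally uniform convergence unless stated otherwise. A \emph{field} is a random continuous function on $\R^d$. Conditional expectations of fields are defined through regular conditional laws, and we always take progressively measurable versions.

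\subsection{Main assumptions}
Fix $\gamma\in\R^{d\times d}$, a horizon $T\in(0,\infty]$ and a discount rate $\rho\ge0$. Put $\TT=[0,T]\cap\R$. If $T=\infty$, we require that $\rho>0$, that $g=0$, and that all Hamiltonians are independent of $t$.

Consider the functions $H:\TT\times\R^d\times\P\times\R^d\to\R$ whose derivatives in $(x,p)$ of every order, including order zero, exist and are jointly continuous. Those for which all the norms
\[
[H]_r:=\sup|H(t,0,m,0)|+\sup|D^2_pH|+\max_{1\le j\le r}\sup\frac{|D^j_{x,p}H|}{1+|p|},\qquad r\ge1,
\]
are finite form a Fr\'echet space. Let $\Ham$ be the subset on which $D_p^2H\ge cI$ for some $c>0$ and, if $T=\infty$, also $|D_xH|\le C+L|p|$ for some $C<\infty$ and $L<\rho$. This set is open for $[\,\cdot\,]_1$, so it is a Baire space.

\begin{assumptionA}
The Hamiltonian $H$ belongs to $\Ham$. The function $g:\R^d\times\P\to\R$ and all its $x$-derivatives are jointly continuous. The function $g(0,\cdot)$ is bounded, as is each $x$-derivative of $g$ of positive order.
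\end{assumptionA}

Assumption A is in force throughout. The running reward is $f(t,x,m,a)=\inf_p(H(t,x,m,p)-a\cdot p)$. It is continuous and concave in $a$, and $|f|\le C(1+|x|)$ for bounded $a$. Moreover,
\begin{align}\label{eq:fenchel}
a\cdot p+f(t,x,m,a)\le H(t,x,m,p),\quad\text{with equality if and only if } a=D_pH(t,x,m,p).
\end{align}
A constant invertible volatility in front of $W^i$ can be reduced to the identity by a linear change of variables.

\subsection{Weak and Markov equilibria}

An \emph{environment} starting from $(t,m)\in\TT\times\P$ is a probability space with a filtration $\FF=(\F_s)_{s\ge t}$, a continuous adapted $\P$-valued process $\mu$ with $\mu_t=m$, and an $\FF$-Brownian motion $B$ with $B_t=0$. We require $\FF$ to be the raw filtration of some continuous process with values in a Polish space. In particular,
\begin{align}\label{eq:leftcont}
\F_s=\textstyle\bigvee_{\tau<s}\F_\tau,\qquad s>t.
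\end{align}
Adjoin an initial state $X_t\sim m$ and a Brownian motion $W$, independent of each other and of $\F_T$. Let $(\G_s)$ be the completed filtration generated by $\FF$, $X_t$ and $W$. A \emph{control} is a bounded $(\G_s)$-progressive process $\alpha$ in $\R^d$. Its state solves $dX_s=\alpha_sds+dW_s+\gamma dB_s$, and its reward is $\E J_t(\alpha)$, where
\[
J_t(\alpha)=\int_t^Te^{-\rho(s-t)}f(s,X_s,\mu_s,\alpha_s)\,ds+e^{-\rho(T-t)}g(X_T,\mu_T).
\]
The \emph{value function} $u_s(x)$ is the essential supremum of $\E[J_s(\alpha)\,|\,\F_s]$ for a player who starts from $x$ at time $s$. We show in Section \ref{se:estimates} that $u_s$ is smooth and that the optimal control exists and is unique.

\begin{definition}\label{def:weak}
A \emph{weak mean field equilibrium} (weak MFE) from $(t,m)$ is an environment, with $\FF$ generated by $(\mu,B)$, whose optimal state satisfies $\mu_s=\L(X_s\,|\,\F_s)$ a.s.\ for each $s\ge t$. It is \emph{fully Markov}, with feedback $\alpha$, if $\alpha$ is a Borel function and the optimal control equals $\alpha(s,X_s,\mu_s)$, $ds\otimes d\PP$-a.e.
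\end{definition}

We identify a weak MFE with the law of $(\mu,B)$, extending the paths as constants before time $t$. For $T<\infty$, this is the equilibrium concept of \cite[Definition 2.7]{LLF} with a large ball as action set; see Remark \ref{re:LLF}.

\begin{definition}\label{def:MPE}
A \emph{Markov perfect equilibrium} is a Borel family $(P_{t,m})_{(t,m)\in\TT\times\P}$ such that:
\begin{enumerate}[(1)]
\item Each $P_{t,m}$ is a fully Markov weak MFE from $(t,m)$, with a feedback that does not depend on $(t,m)$.
\item For each $s\ge t$, the conditional law under $P_{t,m}$ of $(\mu_\tau,B_\tau-B_s)_{\tau\ge s}$ given $\F_s$ is a.s.\ $P_{s,\mu_s}$.
\end{enumerate}
When $T=\infty$, it is \emph{stationary} if $P_{t,m}$ is the time translate of $P_{0,m}$ and the feedback does not depend on time.
\end{definition}

\subsection{The feedback theorem}

\begin{theorem}\label{th:feedback}
For each $g$ there is a dense $G_\delta$ set $\Gen\subset\Ham$, not depending on $\gamma$, with the following property. For each $H\in\Gen$ there is a Borel map $\Psi:\P\to C^\infty(\R^d;\R^d)$ such that, in every weak MFE from every $(t,m)$,
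\[
\nabla u_s=\Psi(\mu_s)\quad\text{a.s., for each } s>t.
\]
In particular, every weak MFE is fully Markov, with the feedback
\begin{align}\label{eq:feedback}
\alpha^*(s,x,m)=D_pH\big(s,x,m,\Psi(m)(x)\big).
\end{align}
\end{theorem}

When $\gamma=0$, the deterministic equilibria $(\mu_s,\nabla u_s)$ are the characteristics of the master equation. The theorem says that two of them cannot cross after their initial times: if they visit the same measure, they do so with the same $\nabla u$. A property of this kind is known for the \emph{minimizers} in a potential game \cite{BC}. Here it holds for all equilibria, however many there are.

\begin{remark}\label{re:perturb}
The perturbations we use do not involve $(t,m)$. The proof shows that, for any $H_0\in\Ham$, a generic $\Theta\in C_b^\infty(\R^d\times\R^d)$ near zero (in the usual Fr\'echet topology) satisfies $H_0+\Theta(x,p)\in\Gen$. Any additional regularity of $H_0$ in $(t,m)$ is therefore preserved.
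\end{remark}

To draw the consequence for the $n$-player games, we recall \cite[Theorem 2.11]{LLF}. Let $T<\infty$, and restrict the actions in \eqref{eq:nplayer} to a sufficiently large closed ball. Assume that $\mu^n_0\to\lambda$ in probability in $\P$, and that $\sup_n\frac1n\sum_k\E|X^{n,k}_0|^{p'}<\infty$ for some $p'>2$. Take any Markovian or path-dependent closed-loop $\epsilon_n$-Nash equilibria, with $\epsilon_n\to0$. Then the laws of $(\mu^n,B)$ on $C([0,T];\P\times\R^d)$ are precompact, and each limit is a weak MFE from $(0,\lambda)$. Theorem \ref{th:feedback} now gives the following.

\begin{corollary}\label{co:limit}
In this setting, suppose $H\in\Gen$. Then every limit in law $(\mu,B)$ of $(\mu^n,B)$ satisfies
\[
dX_s=\alpha^*(s,X_s,\mu_s)\,ds+dW_s+\gamma\,dB_s,\qquad \mu_s=\L(X_s\,|\,\F^{\mu,B}_s),
\]
and $\alpha^*$ is optimal among all controls, including those that use the history of $(\mu,B)$.
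\end{corollary}

\subsection{Markov perfect equilibria and the master equation}

\begin{theorem}\label{th:MPE}
Let $H\in\Gen$.
\begin{enumerate}[(a)]
\item There is a Markov perfect equilibrium $(P_{t,m})$. If $T=\infty$, it can be taken stationary.
\item Its value $U(t,x,m)$ is Borel, and is smooth in $x$ with bounded derivatives of every positive order. Under each $P_{t,m}$, the population moves with the drift $D_pH(s,x,\mu_s,\nabla_xU(s,x,\mu_s))$. With $X^0_s=x+W_s-W_t+\gamma B_s$, we have for all $(t,x,m)$
\begin{align}\label{eq:integral}
\begin{split}
U(t,x,m)=\E^{P_{t,m}}\Big[&e^{-\rho(T-t)}g(X^0_T,\mu_T)\\
&+\int_t^Te^{-\rho(s-t)}H\big(s,X^0_s,\mu_s,\nabla_xU(s,X^0_s,\mu_s)\big)\,ds\Big].
\end{split}
\end{align}
\item Let $T<\infty$ and $\lambda\in\P$, and let $\phi:[0,T]\times\P\to\R$ be bounded and continuous. Then the equilibrium can be chosen so that $P_{0,\lambda}$ maximizes $\E\int_0^T\phi(s,\mu_s)ds$ over all weak MFE from $(0,\lambda)$.
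\end{enumerate}
\end{theorem}

Identity \eqref{eq:integral} is \eqref{eq:master} integrated along its characteristics, and this is the sense in which we solve the master equation. It is in the spirit of the definition in \cite{BLL}, with no regularity in $m$. The characteristics form a Markov process, which may be random even if $\gamma=0$.

Part (c) shows that Markov perfection is of little use for selection. For example, let $\gamma=0$, let $(m_s)$ be any deterministic equilibrium, and take $\phi(s,m)=-(1\wedge\mathcal W_1(m,m_s))$. Then $(m_s)$ is the path from $(0,m_0)$ of some Markov perfect equilibrium.

\subsection{Genericity cannot be dropped}

Write $\overline m=(\overline m_1,\overline m_2,\overline m_3)$ for the mean of a measure $m$ on $\R^3$.

\begin{theorem}\label{th:example}
Let $d=3$, $T=9$ and $\rho=0$. There are smooth functions $\Phi$ and $\chi$, bounded together with each of their derivatives, such that the game with
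\begin{align}\label{eq:exampledata}
f(t,x,m,a)=-\tfrac12|a|^2+x_3\Phi(t,\overline m),\qquad g(x,m)=x_2\chi(\overline m_3)
\end{align}
satisfies Assumption A and has the following properties.
\begin{enumerate}[(a)]
\item If $\gamma=\mathrm{diag}(1,0,0)$, no weak MFE from $(0,\delta_0)$ is fully Markov.
\item If $\gamma=0$, no family satisfies condition (1) of Definition \ref{def:MPE}.
\end{enumerate}
In both cases there is no Markov perfect equilibrium.
\end{theorem}

Weak MFE from $(0,\delta_0)$ do exist in this game, and \cite[Theorem 2.11]{LLF} applies to it. So in case (a), no limit of Markovian $n$-player equilibria started at the origin is fully Markov.

\begin{remark}
We note the limits of these results. The map $\Psi$ reads arbitrarily high frequencies of $m$. We claim no continuity for $\Psi$ or $U$, nor that $U$ is a limit of $n$-player value functions. The generic set is reached by perturbing the control cost, and we do not know whether perturbing only a state cost would suffice. Lastly, the common noise in Theorem \ref{th:example}(a) has rank one, and we have no example with invertible $\gamma$.
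\end{remark}

\subsection{Ideas of the proofs}

The future of an equilibrium affects incentives before time $s$ only through $\nabla u_s$. Continuations with the same $(\mu_s,\nabla u_s)$ can therefore be exchanged, and Krylov's selection can be carried out on this enlarged state. The real task is to eliminate $\nabla u_s$.

Take $d=1$ and $\gamma=0$, and add to $H$ a ripple $\frac12k^{-r}\cos(kx)p^2$. This adds $k^{-r}\cos(kx)\nabla u_s$ to the drift. At frequency $k$, diffusion erases the past in a time of order $k^{-2}$. The density thus carries a ripple of its own, whose local amplitude is proportional to $k^{-r-1}\mu_s\nabla u_s$.

The perturbed coefficients are bounded in $C^r$ uniformly in $k$. Parabolic smoothing gives half a derivative more for both $\nabla u$ and $\mu$, so all other contributions at frequency $k$ are $O(k^{-r-3/2})$. This is an a priori estimate. We never compare equilibria of the perturbed and unperturbed games, which is why non-uniqueness does no harm. A generic Hamiltonian contains such ripples at infinitely many scales, and $\nabla u_s$ is recovered exactly in the limit.

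A common noise moves the population by a distance comparable to the wavelength during the time $k^{-2}$. This multiplies the signal by a random factor of order one. The factors at well separated scales are almost uncorrelated, so we can remove them by averaging over scales.

\section{Estimates}\label{se:estimates}

Fix an environment starting from $(t,m)$. We use a mild form of the stochastic MFG system, based on the usual change of variables $x\mapsto x+\gamma B_s$ (see \cite{CDLL}). For $s\le\tau$, define the random operator
\[
S_{s,\tau}\varphi(x)=(G_{\tau-s}*\varphi)\big(x+\gamma(B_\tau-B_s)\big).
\]
Then $S_{s,s'}S_{s',\tau}=S_{s,\tau}$. Given a bounded progressive $\R^d$-valued field $q$, put
\begin{gather*}
H_s=H(s,\cdot,\mu_s,q_s(\cdot)),\qquad \beta_s=D_pH(s,\cdot,\mu_s,q_s(\cdot)),\\
Y_s=e^{-\rho(T-s)}S_{s,T}g(\cdot,\mu_T)+\int_s^Te^{-\rho(\tau-s)}S_{s,\tau}H_\tau\,d\tau.
\end{gather*}
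The Hamilton--Jacobi and Fokker--Planck equations are
\begin{gather}
q_s=\E[\nabla Y_s\,|\,\F_s]\quad\text{a.s., for a.e. } s\ge t,\tag{HJ}\label{HJ}\\
\langle\mu_s,\varphi\rangle=\langle\mu_{s_0},S_{s_0,s}\varphi\rangle+\int_{s_0}^s\langle\mu_\tau,\beta_\tau\cdot\nabla S_{\tau,s}\varphi\rangle\,d\tau.\tag{FP}\label{FP}
\end{gather}
The second is required to hold a.s., simultaneously for all $t\le s_0\le s$ and $\varphi\in C_b^\infty$. By continuity and the semigroup property, it suffices to check it for $s_0=t$ and for each fixed $(s,\varphi)$. We will often use the identity, for $s\le s'$,
\begin{align}\label{eq:restart}
\nabla Y_s=e^{-\rho(s'-s)}S_{s,s'}\nabla Y_{s'}+\int_s^{s'}e^{-\rho(\tau-s)}\nabla S_{s,\tau}H_\tau\,d\tau.
\end{align}

For $\kappa\in\{1,\infty\}$ and an integer $j\ge0$, set
\[
\|w\|_{j,\kappa}=\sum_{l\le j}\|\nabla^lw\|_{L^\kappa},\qquad
\|w\|_{j+\frac12,\kappa}=\|w\|_{j,\kappa}+\sup_{y\ne0}\frac{\|\nabla^jw(\cdot+y)-\nabla^jw\|_{L^\kappa}}{|y|^{1/2}}.
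\]
For $\theta\in\{0,\frac12,1,\ldots\}$ and $0<\tau\le1$, we have
\begin{align}\label{eq:heat}
\|vw\|_{\theta,\kappa}\le C\|v\|_{\theta,\infty}\|w\|_{\theta,\kappa},\qquad
\|\nabla G_\tau*w\|_{\theta+\frac12,\kappa}\le C\tau^{-3/4}\|w\|_{\theta,\kappa}.
\end{align}
The first bound is the Leibniz rule. The second uses $\|\nabla G_\tau\|_{L^1}\le C\tau^{-1/2}$ for the lower order terms. For the top order term, use $\|\nabla G_\tau(\cdot+y)-\nabla G_\tau\|_{L^1}\le C|y|^{1/2}\tau^{-3/4}$ if $\theta$ is an integer. Otherwise, use $\int\nabla^2G_\tau=0$ and $\int|y|^{1/2}|\nabla^2G_\tau(y)|dy\le C\tau^{-3/4}$.

The first lemma does not use the convexity of $H$.

\begin{lemma}\label{le:smooth}
Let $q$ solve \eqref{HJ} with $|q|\le R$, and let $r\ge1$. Suppose the $(x,p)$-derivatives of $H$ of orders $1,\ldots,r$ are bounded by $N$ on $\{|p|\le R\}$. Then
\[
\|q_s\|_{r+\frac12,\infty}\le C\quad\text{a.s., for a.e. } s.
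\]
Suppose also that \eqref{FP} holds, and that the derivatives of $D_pH$ of order at most $r$ are bounded by $N$ on $\{|p|\le R\}$. Then a.s.
\[
\|\mu_s\|_{r+\frac12,1}\le C\quad\text{for all } s\ge t+1/r.
\]
The constant $C$ depends only on $r,N,R,d$ and $g$.
\end{lemma}

\begin{proof}
Suppose that $\|q_s\|_{\theta,\infty}\le C$ a.e., for some $\theta\le r$. This is true for $\theta=0$. Take $s'=(s+1)\wedge T$ in \eqref{eq:restart}, and condition on $\F_{s'}$ and then on $\F_s$. For a.e.\ $s$, the first term involves either $S_{s,s+1}q_{s+1}$ or $S_{s,T}\nabla g(\cdot,\mu_T)$, and both are bounded in each of our $L^\infty$ norms.

In the integral, write $H_\tau=H(\tau,\cdot,\mu_\tau,0)+w_\tau$. The chain rule gives $\|w_\tau\|_{\theta,\infty}\le C$, and we have $\|D_xH(\tau,\cdot,\mu_\tau,0)\|_{r-1,\infty}\le C$. Hence \eqref{eq:heat} gives
\[
\|\nabla S_{s,\tau}w_\tau\|_{\theta+\frac12,\infty}+\|S_{s,\tau}D_xH(\tau,\cdot,\mu_\tau,0)\|_{r+\frac12,\infty}\le C(\tau-s)^{-3/4},
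\]
which is integrable in $\tau$. Conditional expectation preserves these bounds, so $\|q_s\|_{\theta+1/2,\infty}\le C$. The first claim follows after $2r+1$ steps.

For the second claim, note that now $\|\beta_s\|_{r,\infty}\le C$. Let $\delta=1/(r(2r+1))$. For $s\ge t+\delta$, \eqref{FP} reads
\[
\mu_s=S^*_{s-\delta,s}\mu_{s-\delta}-\int_{s-\delta}^s\operatorname{div}S^*_{\tau,s}(\beta_\tau\mu_\tau)\,d\tau,
\]
where the adjoint $S^*$ is again a translated heat convolution. The same formula on $[t,s]$ shows that $\mu_s$ has a density for $s>t$, so $\|\mu_s\|_{0,1}=1$. The first term on the right is bounded in each of our $L^1$ norms. By \eqref{eq:heat}, a bound on $\|\mu_\tau\|_{\theta,1}$ for $\tau\in(s-\delta,s)$, with $\theta\le r$, therefore gives a bound on $\|\mu_s\|_{\theta+1/2,1}$. Again $2r+1$ steps suffice.
\end{proof}

In particular, every solution of \eqref{HJ} is smooth in $x$, with bounded derivatives of each order.

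\begin{lemma}\label{le:duality}
Let $X$ be the state of a control $\alpha$, started at a time $s_0\ge t$ with any law $m'\in\P$. Let $\Gamma$ and $(K_s)$ be $\F_T$-measurable fields, jointly measurable, uniformly Lipschitz and uniformly bounded at the origin, with $\Gamma=0$ if $T=\infty$. Set
\[
w_s=\E\Big[e^{-\rho(T-s)}S_{s,T}\Gamma+\int_s^Te^{-\rho(\tau-s)}S_{s,\tau}K_\tau\,d\tau\,\Big|\,\F_s\Big].
\]
Then
\[
\langle m',w_{s_0}\rangle=\E\Big[e^{-\rho(T-s_0)}\Gamma(X_T)+\int_{s_0}^Te^{-\rho(s-s_0)}\big(K_s-\alpha_s\cdot\nabla w_s\big)(X_s)\,ds\,\Big|\,\F_{s_0}\Big].
\]
\end{lemma}

\begin{proof}
The process $W$ remains a Brownian motion in the filtration $(\F_T\vee\G_\tau)$. Let $\varphi$ be a field of the same kind as $K_s$. Apply It\^o's formula in $\tau$ to $S_{\tau,s}\varphi(X_\tau)=(G_{s-\tau}*\varphi)(X_\tau-\gamma B_\tau+\gamma B_s)$, to get
\begin{align}\label{eq:ito}
\E[\varphi(X_s)\,|\,\F_T]=\langle m',S_{s_0,s}\varphi\rangle+\E\Big[\int_{s_0}^s\alpha_\tau\cdot\nabla S_{\tau,s}\varphi(X_\tau)\,d\tau\,\Big|\,\F_T\Big].
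\end{align}
Use this for $\Gamma$ and for each $K_s$, insert the discount factors, and integrate. By Fubini's theorem, the terms containing $\alpha$ add up to $\int_{s_0}^Te^{-\rho(\tau-s_0)}\alpha_\tau\cdot\nabla\widetilde w_\tau(X_\tau)d\tau$, where $\widetilde w_\tau$ is the field inside the conditional expectation defining $w_\tau$. The pair $(\alpha_\tau,X_\tau)$ is $\G_\tau$-measurable, and $\E[\nabla\widetilde w_\tau\,|\,\G_\tau]=\nabla w_\tau$ by independence. Conditioning on $\F_{s_0}$ proves the claim.
\end{proof}

\begin{lemma}\label{le:verify}
Let $q$ solve \eqref{HJ}. Then $u_s=\E[Y_s\,|\,\F_s]$ for each $s$, so that $q_s=\nabla u_s$ for a.e.\ $s$. The unique optimal control is $\alpha_s=\beta_s(X_s)$. Its state satisfies $\mu_s=\L(X_s\,|\,\F_s)$ for all $s$ if and only if \eqref{FP} holds, and in that case $\mu_s$ a.s.\ has full support for $s>t$.
\end{lemma}

\begin{proof}
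Lemma \ref{le:duality}, with $\Gamma=g(\cdot,\mu_T)$ and $K_s=H_s$, gives
\begin{align*}
&\langle m',\E[Y_{s_0}|\F_{s_0}]\rangle-\E[J_{s_0}(\alpha)\,|\,\F_{s_0}]\\
&\qquad=\E\Big[\int_{s_0}^Te^{-\rho(s-s_0)}\big(H_s(X_s)-\alpha_s\cdot q_s(X_s)-f(s,X_s,\mu_s,\alpha_s)\big)ds\,\Big|\,\F_{s_0}\Big].
\end{align*}
By \eqref{eq:fenchel}, this is nonnegative, and it vanishes exactly when $\alpha_s=\beta_s(X_s)$ a.e. The state equation with drift $\beta$ has a unique strong solution, since $\beta$ is bounded and Lipschitz. This proves the first two assertions.

Let $\nu_s=\L(X_s\,|\,\F_s)$ for the optimal state. By independence, $\nu_s=\L(X_s\,|\,\F_T)$. By \eqref{eq:ito}, $\nu$ solves \eqref{FP}, viewed as a linear equation with the given drift $\beta$. The total variation distance $D_s$ between two solutions of this linear equation started from $m$ satisfies $D_s\le C\int_t^s(s-\tau)^{-1/2}D_\tau d\tau$, so it vanishes. Thus $\nu=\mu$ if and only if $\mu$ satisfies \eqref{FP}. Finally, Girsanov's theorem, applied conditionally on $\F_T$, shows that $\nu_s$ is equivalent to Lebesgue measure.
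\end{proof}

\begin{proposition}\label{pr:HJ}
There are constants $R_0,R_1,\ldots$, depending only on the data of the game, such that in every environment \eqref{HJ} has a unique solution, and it takes values in
\[
\Q:=\{z\in C^\infty(\R^d;\R^d):\|\nabla^jz\|_{L^\infty}\le R_j\text{ for all } j\ge0\}.
\]
Also $\nabla u_s\in\Q$ a.s., for each $s$. If $T=\infty$, the same constants serve for every finite horizon with $g=0$.
\end{proposition}

The set $\Q$ is convex, compact and invariant under translations of $x$. On $\Q$, convergence at the rational points is the same as locally uniform convergence of all derivatives.

\begin{proof}
Uniqueness follows from Lemma \ref{le:verify}.

\noindent\textbf{Step 1.} Let $T<\infty$. Choose $\pi\in C_b^\infty(\R^d;\R^d)$ with $|\pi(p)|\le|p|$ everywhere and $\pi(p)=p$ for $|p|\le M$. Replace $H$ by $H^M(t,x,m,p)=H(t,x,m,\pi(p))$. Splitting $H_\tau$ as in Lemma \ref{le:smooth}, we see that $q\mapsto(\E[\nabla Y_s|\F_s])_s$ maps bounded fields to bounded fields. Since $H^M$ is Lipschitz in $p$ and $\|\nabla G_\tau\|_{L^1}\le C\tau^{-1/2}$, this map is a contraction for the norm $\operatorname{ess\,sup}_{s,\omega}e^{-c(T-s)}\|q_s\|_{L^\infty}$, if $c$ is large. Its fixed point $q$ is a gradient, and it is smooth by Lemma \ref{le:smooth}.

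Let $e$ be a unit vector. Apply Lemma \ref{le:duality} with $m'=\delta_x$, with the feedback $D_pH^M(s,\cdot,\mu_s,q_s)$, and with
\[
\Gamma=e\cdot\nabla g(\cdot,\mu_T),\qquad K_s=e\cdot\nabla H^M_s=e\cdot D_xH^M+D_pH^M\cdot\nabla(e\cdot q_s).
\]
Then $w_s=e\cdot q_s$ for a.e.\ $s$, and the integrand reduces to $e\cdot D_xH^M$. Choose $C,L$ with $|D_xH|\le C+L|p|$, and let $N(s)$ be the essential supremum of $|q|$ after time $s$. We obtain, for a.e.\ $s$,
\[
|q_s|\le\|\nabla g\|_{L^\infty}+\int_s^Te^{-\rho(\tau-s)}(C+LN(\tau))\,d\tau.
\]
By Gronwall's inequality, $|q|\le R_0$ with $R_0$ independent of $M$. If $g=0$ and $L<\rho$, we may take $R_0=C/(\rho-L)$ for every horizon. For $M>R_0$ the truncation is inactive. Lemma \ref{le:smooth} supplies $R_1,R_2,\ldots$.

\noindent\textbf{Step 2.} Let $T=\infty$, and let $u^n$ be the value function for the horizon $n$. The optimal controls are bounded uniformly in $n$. Using each of them in the other problem gives, for $s\le n\le n'$,
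\[
|u^n_s(x)-u^{n'}_s(x)|\le C\int_n^\infty e^{-\rho(\tau-s)}(1+|x|+\tau-s)\,d\tau.
\]
So $u^n_s$ converges locally uniformly. Since $\Q$ is compact, $\nabla u^n_s$ converges in $\Q$ for a.e.\ $s$. The limit solves \eqref{HJ}, by dominated convergence.

Finally, in either case $\nabla Y$ is bounded and continuous in time. For $s<T$, the field $\nabla u_s$ is therefore a limit of $\E[q_\tau|\F_s]$ along times $\tau\downarrow s$, and it lies in $\Q$. We enlarge the $R_j$ so that also $\nabla g(\cdot,m)\in\Q$ for all $m$.
\end{proof}

\begin{remark}\label{re:LLF}
Let $A$ be a closed ball containing all values of $D_pH$ on $\{|p|\le R_0\}$, and let $T<\infty$. The game with action set $A$ and drift $b=a$ satisfies Assumption A of \cite{LLF} with $p=1$, provided the initial law has a moment of order greater than two. In any environment generated by $(\mu,B)$, the unique optimal control is an $A$-valued function of $(s,X_s)$ and the past of $(\mu,B)$. Restricting the player to such controls, as \cite{LLF} does, thus leads to the same equilibria as Definition \ref{def:weak}. Since $b$ is Lipschitz in $x$, the existence theorem \cite[Theorem 2.10]{LLF}, which derives from \cite{CDL}, gives a weak MFE from every compactly supported initial law.
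\end{remark}

A \emph{solution of the MFG system} from $(t,m)$ will mean an environment together with a $\Q$-valued field $q$ satisfying \eqref{HJ} and \eqref{FP}. By Lemma \ref{le:verify}, weak MFE are exactly the solutions whose filtration is generated by $(\mu,B)$. We close the section with two facts about regularity in time. The second is in the spirit of \cite{MeyerZheng}.

\begin{lemma}\label{le:time}
Let $q$ solve \eqref{HJ}, and set $\widetilde q_s(x)=q_s(x+\gamma B_s)$.
\begin{enumerate}[(a)]
\item For each $s>t$, a.s., $q_\tau\to\nabla u_s$ in $\Q$ as $\tau\uparrow s$ outside a Lebesgue null set.
\item For finite $T'\le T$ and $0<h<T'-t$, we have $\E\int_t^{T'-h}|\widetilde q_{s+h}(x)-\widetilde q_s(x)|^2ds\le C(1+T')h$, with $C$ independent of $x$ and of the environment.
\end{enumerate}
\end{lemma}

\begin{proof}
The field $Z_s(x)=\nabla Y_s(x+\gamma B_s)$ has bounded $x$-derivatives of every order, and
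\[
\partial_sZ_s=\rho Z_s-\tfrac12\Delta Z_s-\nabla H_s(\cdot+\gamma B_s).
\]
It is thus bounded and Lipschitz in $s$, with deterministic constants. Also $\widetilde q_s=\E[Z_s|\F_s]$ for a.e.\ $s$.

For (a), note that $\widetilde q_\tau(x)=\E[Z_s(x)|\F_\tau]+O(s-\tau)$ for a.e.\ $\tau<s$. This martingale agrees a.s.\ with its c\`adl\`ag regularization at all but countably many $\tau$. By \eqref{eq:leftcont}, the regularization converges a.s.\ to $\E[Z_s(x)|\F_s]=\nabla u_s(x+\gamma B_s)$ as $\tau\uparrow s$. Apply this for all rational $x$, and use Fubini's theorem and the continuity of $B$.

For (b), integrate in $s$ the relation
\[
\E|\widetilde q_{s+h}(x)-\widetilde q_s(x)|^2=\E|\widetilde q_{s+h}(x)|^2-\E|\widetilde q_s(x)|^2-2\E\big[\widetilde q_s(x)\cdot(Z_{s+h}(x)-Z_s(x))\big].
\]
The first two terms on the right telescope, and the last is $O(h)$.
\end{proof}

\section{Proof of the feedback theorem}\label{se:feedback}

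\subsection{The response to a ripple}

For each integer $r\ge2$, fix $h_r\in C_c^\infty(\R^d)$ with $h_r(p)=\frac12|p|^2$ for $|p|\le r$. For $k\in\N$ and $\ell\in\{1,\ldots,d\}$, define
\[
\Theta_{r,k,\ell}(x,p)=k^{-r}\cos(kx_\ell)\,h_r(p).
\]
Let $e_\ell$ be the $\ell$-th basis vector. Given a time $s$, write
\[
E_\tau(\xi)=\exp\Big(-\tfrac12|\xi|^2\tau-\ii\xi\cdot\gamma(B_s-B_{s-\tau})\Big).
\]

\begin{lemma}\label{le:ripple}
For all integers $r\ge2$ and $N\ge1$ there is $K(r,N)\ge2r^2$, depending otherwise only on $d$ and $g$, with the following property. Suppose that $H\in\Ham$ satisfies
\begin{align}\label{eq:ripple}
[H-\Theta_{r,k,\ell}]_{r+2}<N,\qquad k\ge K(r,N).
\end{align}
Consider a solution of the MFG system from $(t,m)$ with $|q|\le r$. Let $s\ge t+2/r$ and $|\eta|\le r$, and set $\xi=ke_\ell+\eta$. Then a.s.
\begin{align}\label{eq:response}
\Big|2\ii k^{r+1}\widehat\mu_s(\xi)-k\int_0^{1/r}E_\tau(\xi)\,\xi\cdot(q_{s-\tau}\mu_{s-\tau})^\wedge(\eta)\,d\tau\Big|\le\frac1r.
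\end{align}
\end{lemma}

\begin{proof}
Let $k\ge2r^2$, so that $k/2\le|\xi|\le2k$. Constants below depend only on $r,N,d$ and $g$. Put $H^0=H-\Theta_{r,k,\ell}$. Any derivative of $\Theta_{r,k,\ell}$ involving at most $r$ differentiations in $x$ is bounded uniformly in $k$. Both parts of Lemma \ref{le:smooth} therefore apply, with constants independent of $k$. For a.e.\ $v\in[s-1/r,s]$, we get
\[
\|q_v\|_{r+\frac12,\infty}+\|\mu_v\|_{r+\frac12,1}\le C.
\]
Since $|q|\le r$, the drift is
\[
\beta_v=\beta^0_v+k^{-r}\cos(kx_\ell)\,q_v,\qquad \beta^0_v:=D_pH^0(v,\cdot,\mu_v,q_v).
\]
The derivatives of $D_pH^0$ up to order $r+1$ are bounded on $\{|p|\le r\}$, so $\|\beta^0_v\|_{r+1/2,\infty}\le C$. By \eqref{eq:heat}, both $\beta_v^0\mu_v$ and $q_v\mu_v$ are bounded in $\|\cdot\|_{r+1/2,1}$.

For any $w$ and $\zeta\neq 0$ we have $|\widehat w(\zeta)|\le C|\zeta|^{-r-1/2}\|w\|_{r+1/2,1}$. Indeed, translating $\nabla^rw$ by $\pi\zeta/|\zeta|^2$ changes the sign of its Fourier transform at $\zeta$. Consequently,
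\begin{align}\label{eq:flux}
\begin{split}
(\beta_v\mu_v)^\wedge(\xi)&=(\beta^0_v\mu_v)^\wedge(\xi)+\tfrac12k^{-r}\big((q_v\mu_v)^\wedge(\eta)+(q_v\mu_v)^\wedge(2ke_\ell+\eta)\big)\\
&=\tfrac12k^{-r}(q_v\mu_v)^\wedge(\eta)+O(k^{-r-1/2}).
\end{split}
\end{align}
Now use \eqref{FP} on $[s-1/r,s]$ with $\varphi(x)=e^{-\ii\xi\cdot x}$:
\[
\widehat\mu_s(\xi)=E_{1/r}(\xi)\,\widehat\mu_{s-1/r}(\xi)-\ii\int_0^{1/r}E_\tau(\xi)\,\xi\cdot(\beta_{s-\tau}\mu_{s-\tau})^\wedge(\xi)\,d\tau.
\]
Multiply by $2\ii k^{r+1}$, insert \eqref{eq:flux}, and use $|E_\tau(\xi)|\le e^{-k^2\tau/8}$. The left side of \eqref{eq:response} is then at most
\[
2k^{r+1}e^{-k^2/(8r)}+Ck^{-1/2}.
\]
Choose $K(r,N)$ so that this is at most $1/r$ for all $k\ge K(r,N)$.
\end{proof}

\subsection{The generic set}

Let $\mathcal O_{r,\ell}$ be the set of $H\in\Ham$ that satisfy \eqref{eq:ripple} for some $N$ and $k$. It is open. Define
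\[
\Gen=\bigcap_{\ell=1}^d\ \bigcap_{n\ge2}\ \bigcup_{r\ge n}\mathcal O_{r,\ell}.
\]
We check that each union is dense. Let $H\in\Ham$ and $j\ge1$. Choose $r>\max(n,j)$ and then $N>[H]_{r+2}$. As $k\to\infty$, we have $[\Theta_{r,k,\ell}]_j\to0$, and $H+\Theta_{r,k,\ell}$ eventually belongs to $\mathcal O_{r,\ell}$. By Baire's theorem, $\Gen$ is a dense $G_\delta$. The same argument in $C_b^\infty(\R^d\times\R^d)$ justifies Remark \ref{re:perturb}.

\subsection{Averaging over scales}

Theorem \ref{th:feedback} follows from Lemma \ref{le:verify} and the next proposition, which allows filtrations larger than that of $(\mu,B)$.

\begin{proposition}\label{pr:decode}
Let $H\in\Gen$. There is a Borel map $\Psi:\P\to\Q$ such that every solution of the MFG system from any $(t,m)$ satisfies $\E[\nabla Y_s\,|\,\F_s]=\Psi(\mu_s)$ a.s., for each $s>t$.
\end{proposition}

\begin{proof}
For each $\ell$, choose a sequence $(r_j,k_j,N_j)$ satisfying \eqref{eq:ripple}, with $R_0\le r_j\to\infty$. Passing to a subsequence, we may assume $k_{j+1}\ge2k_j$. These choices depend only on the game. Define continuous functions on $\P$ by
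\[
D_j^{\ell,\eta}(m)=2\ii k_j^{r_j+1}\,\widehat m(k_je_\ell+\eta).
\]
Fix a solution, a time $s>t$, and $(\ell,\eta)$. Write $z=\nabla u_s=\E[\nabla Y_s|\F_s]$, with components $z_\ell$.

\noindent\textbf{Step 1.} We claim that a.s.
\begin{align}\label{eq:step1}
D_j^{\ell,\eta}(\mu_s)-V_j\,(z_\ell\mu_s)^\wedge(\eta)\to0,\qquad\text{where } V_j:=k_j^2\int_0^{s-t}E_\tau(k_je_\ell)\,d\tau.
\end{align}
Lemma \ref{le:ripple} applies for large $j$, with $\xi_j=k_je_\ell+\eta$. Substitute $\tau=y/k_j^2$ in \eqref{eq:response} and in $V_j$. Both upper limits of integration tend to infinity, and both integrands are dominated by $Ce^{-y/8}$. For fixed $y$, we have $\xi_j/k_j\to e_\ell$ and
\[
\frac{E_\tau(\xi_j)}{E_\tau(k_je_\ell)}=\exp\Big(-\big(k_j\eta_\ell+\tfrac12|\eta|^2\big)\tau-\ii\eta\cdot\gamma(B_s-B_{s-\tau})\Big)\to1.
\]
By Lemma \ref{le:time}(a) and the continuity of $\mu$, we also have $(q_{s-\tau}\mu_{s-\tau})^\wedge(\eta)\to(z\mu_s)^\wedge(\eta)$ for a.e.\ $y$. Dominated convergence gives \eqref{eq:step1}.

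\noindent\textbf{Step 2.} Let $\sigma_\ell=|\gamma^\top e_\ell|$. We show that
\begin{align}\label{eq:step2}
\frac1n\sum_{j=1}^nV_j\to\frac{2}{1+\sigma_\ell^2}\quad\text{a.s.}
\end{align}
The process $b_\tau=e_\ell\cdot\gamma(B_s-B_{s-\tau})$ is a Brownian motion with variance $\sigma_\ell^2\tau$. Hence $|V_j|\le2$ and $\E V_j\to2/(1+\sigma_\ell^2)$. For $k,k'>0$, the Hermitian covariance satisfies
\[
0\le\operatorname{Cov}\big(e^{-\ii kb_\tau},e^{-\ii k'b_{\tau'}}\big)=e^{-\frac12\operatorname{Var}(kb_\tau-k'b_{\tau'})}\big(1-e^{-\sigma_\ell^2kk'(\tau\wedge\tau')}\big)\le\sigma_\ell^2kk'\tau'.
\]
Integrating against $k^2e^{-k^2\tau/2}d\tau$ and $k'^2e^{-k'^2\tau'/2}d\tau'$, we get for $j\le j'$
\[
|\operatorname{Cov}(V_j,V_{j'})|\le8\sigma_\ell^2\,k_j/k_{j'}\le8\sigma_\ell^2\,2^{-(j'-j)}.
\]
The average in \eqref{eq:step2} thus has variance $O(1/n)$. By the Borel--Cantelli lemma, it converges a.s.\ along the perfect squares. Since the $V_j$ are bounded, the whole sequence converges.

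\noindent\textbf{Step 3.} By \eqref{eq:step1} and \eqref{eq:step2}, the pair $(\mu_s,z)$ a.s.\ belongs to the set of $(m,z)\in\P\times\Q$ such that $m$ has full support and
\begin{align}\label{eq:decoder}
\lim_{n\to\infty}\frac1n\sum_{j=1}^nD^{\ell,\eta}_j(m)=\frac{2}{1+\sigma_\ell^2}\int_{\R^d}e^{-\ii\eta\cdot x}z_\ell(x)\,m(dx)\quad\text{for all }\ell\text{ and }\eta\in\mathbb Q^d.
\end{align}
This set is Borel, and it does not depend on the solution or on $s$. For a given $m$, \eqref{eq:decoder} determines the measure $zm$. It then determines $z$, because $z$ is continuous and $m$ has full support. The set is therefore the graph of a function. By the Lusin--Souslin theorem, this function and its domain are Borel. Extend it by zero to obtain $\Psi$.
\end{proof}

\section{Constructing Markov perfect equilibria}\label{se:selection}

\subsection{Compactness}

Let $\Omega=C(\TT;\P\times\R^d)\times L^0(\TT;\Q)$, with locally uniform convergence on the first factor and local convergence in measure on the second. This is a Polish space, with coordinates $(\mu,B,q)$. Let $\FF$ be generated by the continuous process $(\mu_s,B_s,\int_0^sq_\tau d\tau)$. The left derivative of the last component provides a progressive version of $q$.

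Let $\Eq(t,m)$ be the set of laws on $\Omega$ under which $(\mu,B,q)$ equals $(m,0,0)$ up to time $t$ and is a solution of the MFG system from $(t,m)$. For $P\in\Eq(t,m)$ the $\sigma$-field $\F_t$ is trivial, and we set
\[
z_t(P)=\E^P[\nabla Y_t]\in\Q.
\]

\begin{lemma}\label{le:compact}
Each $\Eq(t,m)$ is nonempty. If $(t_n,m_n)\to(t,m)$ and $P_n\in\Eq(t_n,m_n)$, then along a subsequence $P_n$ converges weakly to some $P\in\Eq(t,m)$, and $z_{t_n}(P_n)\to z_t(P)$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} We prove tightness. By Lemma \ref{le:verify}, the translate $\widetilde\mu_s$ of $\mu_s$ by $-\gamma B_s$ is the conditional law given $\F_T$ of a Brownian motion with uniformly bounded drift, started from $m_n$. On bounded time intervals, the first moments of these laws are uniformly integrable, and $\mathcal W_1(\widetilde\mu_s,\widetilde\mu_\tau)\le C|s-\tau|^{1/2}$. So $\widetilde\mu$ lies in a deterministic compact set. The laws of $B$ are tight as well.

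By Lemma \ref{le:time}(b) and boundedness, the expected squared $H^{1/4}(0,T')$ norm of $s\mapsto\widetilde q_s(x)$ is bounded uniformly in $n$, for each $x$ and each finite $T'\le T$. The embedding of $H^{1/4}(0,T')$ in $L^2(0,T')$ is compact. Letting $x$ range over $\mathbb Q^d$, we conclude that $\widetilde q$ is tight in $L^0(\TT;\Q)$. Finally, $(\mu,B,q)$ is a continuous function of $(\widetilde\mu,B,\widetilde q)$.

\noindent\textbf{Step 2.} Let $P$ be a limit point. The initial condition and the Brownian property of $B$ in $\FF$ pass to the limit. For fixed $t<s_0\le s$ and $\varphi$, both sides of \eqref{FP} are continuous on $\Omega$. Hence \eqref{FP} holds under $P$, and it extends to $s_0=t$ by continuity.

By dominated convergence, $(s,\omega)\mapsto\nabla Y_s(x)$ is bounded and continuous. This gives the convergence of $z_{t_n}(P_n)$. Next, \eqref{HJ} is equivalent to
\begin{align}\label{eq:tested}
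\E\Big[\zeta\int_{s_1}^{s_2}(q_s-\nabla Y_s)(x)\,ds\Big]=0
\end{align}
for all $x$, all $t<s_1<s_2$, and all bounded continuous $\F_{s_1}$-measurable $\zeta$. Indeed, \eqref{eq:tested} says that the Lipschitz process $\int_t^\cdot(q_s-\E[\nabla Y_s|\F_s])(x)ds$ is a martingale, and such a martingale is zero. The identities \eqref{eq:tested} pass to the limit, so $P\in\Eq(t,m)$.

\noindent\textbf{Step 3.} Let $T<\infty$. By Remark \ref{re:LLF}, $\Eq(t,m)$ is nonempty when $m$ has compact support. Steps 1 and 2 extend this to every $m$.

If $T=\infty$, take a solution for the horizon $n$ with $g=0$. Continue it past time $n$ with $B$ Brownian, $\widetilde\mu$ constant and $q=0$. The estimates of Step 1 are uniform in $n$, by Proposition \ref{pr:HJ}. On any bounded time interval, \eqref{FP} holds for large $n$, and \eqref{eq:tested} holds up to an error $O(e^{-\rho n})$. Any limit point therefore lies in $\Eq(t,m)$.
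\end{proof}

\subsection{Conditioning and pasting}

For $P\in\Eq(t,m)$ and $s>t$, let $P^{s,\omega}$ be a regular conditional law, given $\F_s$, of the restarted path $(\mu_{\cdot\vee s},B_{\cdot\vee s}-B_s,q1_{\{\cdot\ge s\}})$. Given an $\F_s$-measurable kernel $\widetilde P^\omega\in\Eq(s,\mu_s(\omega))$, let $P\otimes_s\widetilde P$ be the law that agrees with $P$ on $\F_s$ and under which the restarted path has conditional law $\widetilde P^\omega$.

\begin{lemma}\label{le:paste}
Let $H\in\Gen$, $P\in\Eq(t,m)$ and $s>t$.
\begin{enumerate}[(a)]
\item For $P$-a.e.\ $\omega$, we have $P^{s,\omega}\in\Eq(s,\mu_s)$ and $z_s(P^{s,\omega})=\Psi(\mu_s)$.
\item If $z_s(\widetilde P^\omega)=\Psi(\mu_s)$ a.s., then $P\otimes_s\widetilde P\in\Eq(t,m)$ and $z_t(P\otimes_s\widetilde P)=z_t(P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\tau\ge s$, the field $Y_\tau$ is unchanged by restarting the path at $s$. Equation \eqref{FP} is pathwise. The Brownian property and \eqref{eq:tested} after time $s$ can be expressed by countably many martingale identities, and these hold under the conditional laws. So $P^{s,\omega}\in\Eq(s,\mu_s)$ a.s. Moreover $z_s(P^{s,\omega})=\E[\nabla Y_s|\F_s]$, which equals $\Psi(\mu_s)$ by Proposition \ref{pr:decode}. This proves (a).

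Under the pasted law, $B$ is an $\FF$-Brownian motion, \eqref{FP} holds by the semigroup property, and \eqref{HJ} holds after time $s$. Let $t\le\tau\le s$. By \eqref{eq:restart}, under both $P$ and the pasted law,
\[
\E[\nabla Y_\tau\,|\,\F_s]=e^{-\rho(s-\tau)}S_{\tau,s}\Psi(\mu_s)+\int_\tau^se^{-\rho(v-\tau)}\nabla S_{\tau,v}H_v\,dv.
\]
The two laws agree on $\F_s$, so $\E[\nabla Y_\tau|\F_\tau]$ is the same under both. This gives \eqref{HJ} before time $s$, and the equality of $z_t$.
\end{proof}

\subsection{Proof of Theorem \ref{th:MPE}}

We apply Krylov's method of successive maximization \cite{Krylov}, \cite[Chapter 12]{SV}, with the initial gradient held fixed.

\noindent\textbf{Step 1.} Define
\[
\Eq_0(t,m,z)=\{P\in\Eq(t,m):z_t(P)=z\},\qquad \mathcal D=\{(t,m,z):\Eq_0(t,m,z)\ne\emptyset\}.
\]
By Lemma \ref{le:compact}, $\mathcal D$ is closed in $\TT\times\P\times\Q$ and has a nonempty section over each $(t,m)$. The same lemma shows that $\Eq_0$ is upper semicontinuous on $\mathcal D$, with compact values.

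Fix a countable family of bounded continuous functions on $\P$ that separates finite measures on $\P$. Enumerate the triples $(n_j,c_j,\phi_j)$, where $n_j$ is a positive integer, $c_j\in\mathbb Q^d$ has $|c_j|\le1$, and $\phi_j$ belongs to the family. Set
\[
\Lambda_j(t,P)=\E^P\int_t^Te^{-n_j(\tau-t)+c_j\cdot B_\tau}\phi_j(\mu_\tau)\,d\tau.
\]
Since $B$ is Gaussian, uniform integrability shows that $\Lambda_j$ is continuous as $P$ ranges over the union of all the sets $\Eq(\cdot,\cdot)$. Let $\Eq_j(t,m,z)$ be the set of maximizers of $\Lambda_j(t,\cdot)$ in $\Eq_{j-1}(t,m,z)$, and let $\Eq_\infty=\bigcap_j\Eq_j$.

By the measurable maximum theorem \cite[Theorem 18.19]{AB}, each $\Eq_j$ is a Borel map from $\mathcal D$ to the nonempty compact sets of laws. So is their Hausdorff limit $\Eq_\infty$. All of these maps admit Borel selections.

\noindent\textbf{Step 2.} We claim that, for each $j$, each $P\in\Eq_j(t,m,z)$ and each $s>t$:
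\begin{enumerate}[(i)]
\item $P^{s,\omega}\in\Eq_j(s,\mu_s,\Psi(\mu_s))$ a.s.;
\item if $\widetilde P^\omega\in\Eq_j(s,\mu_s,\Psi(\mu_s))$ a.s., then $P\otimes_s\widetilde P\in\Eq_j(t,m,z)$.
\end{enumerate}
For $j=0$ this is Lemma \ref{le:paste}. Assume the claim for $j-1$, and let $P\in\Eq_j(t,m,z)$. Take any kernel $\widetilde P$ as in (ii); one exists by measurable selection. Then $P\otimes_s\widetilde P\in\Eq_{j-1}(t,m,z)$, so
\[
0\ge\Lambda_j(t,P\otimes_s\widetilde P)-\Lambda_j(t,P)=\E^P\Big[e^{-n_j(s-t)+c_j\cdot B_s}\big(\Lambda_j(s,\widetilde P^\omega)-\Lambda_j(s,P^{s,\omega})\big)\Big].
\]
The integrand is nonnegative, because $P^{s,\omega}\in\Eq_{j-1}(s,\mu_s,\Psi(\mu_s))$. It therefore vanishes a.s., which proves both (i) and (ii). Property (i) then holds for $j=\infty$ too.

\noindent\textbf{Step 3.} We show that $\Eq_\infty(t,m,z)$ is a single point. Its elements give the same value to every $\Lambda_j$. By uniqueness of Laplace transforms in time, and by continuity of paths, they give the same value to each $\E[e^{c_j\cdot B_\tau}\phi_j(\mu_\tau)]$ for every $\tau\ge t$. By the choice of the $\phi_j$ and uniqueness of moment generating functions, they give the same law to $(\mu_\tau,B_\tau)$. Call it $p_\tau(t,m,z)$. It is Borel in $(t,m,z)$.

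Under any $P\in\Eq_\infty(t,m,z)$ and for $t<s\le\tau$, (i) shows that the conditional law of $(\mu_\tau,B_\tau-B_s)$ given $\F_s$ is $p_\tau(s,\mu_s,\Psi(\mu_s))$. This determines the finite-dimensional distributions of $(\mu,B)$. Since $q_s=\Psi(\mu_s)$ for a.e.\ $s$, it determines $P$. We denote this law by $P_{t,m,z}$.

\noindent\textbf{Step 4.} Choose a Borel map $\bar z$ with $(t,m,\bar z(t,m))\in\mathcal D$ for all $(t,m)$, and with
\begin{align}\label{eq:choice}
\bar z(t,m)=\Psi(m)\quad\text{whenever }(t,m,\Psi(m))\in\mathcal D.
\end{align}
Put $P_{t,m}=P_{t,m,\bar z(t,m)}$. For $s>t$, (i) shows that $(s,\mu_s,\Psi(\mu_s))\in\mathcal D$ a.s., and that the conditional law of the restarted path is
\[
P_{s,\mu_s,\Psi(\mu_s)}=P_{s,\mu_s}.
\]
Because $q_s=\Psi(\mu_s)$ for a.e.\ $s$, the filtration $\FF$ is generated by $(\mu,B)$ up to null sets. By Lemma \ref{le:verify}, the $(\mu,B)$-marginal of $P_{t,m}$ is a weak MFE with the feedback \eqref{eq:feedback}. These marginals form a Markov perfect equilibrium.

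If $T=\infty$, time translation maps $\Eq_j(0,m,z)$ onto $\Eq_j(t,m,z)$ for every $j$. We may then take $\bar z$ independent of $t$, and the equilibrium is stationary. This proves (a).

By Lemma \ref{le:verify}, the value is $U(t,x,m)=\E^{P_{t,m}}[Y_t(x)]$. Thus $\nabla_xU(t,\cdot,m)=\bar z(t,m)\in\Q$. It follows that $q_s=\nabla_xU(s,\cdot,\mu_s)$ a.e.\ under each $P_{t,m}$. Substituting this into the definitions of $\beta$ and $Y_t$ gives (b).

For (c), insert $\Lambda(t,P)=\E^P\int_t^T\phi(\tau,\mu_\tau)d\tau$ at the head of the list of functionals. Steps 1--3 are unchanged. Let $P^*$ maximize $\Lambda(0,\cdot)$ on the compact set $\Eq(0,\lambda)$, and redefine $\bar z(0,\lambda)=z_0(P^*)$. This is allowed, since \eqref{eq:choice} was used only at positive times. Then $\Lambda(0,P_{0,\lambda})=\Lambda(0,P^*)$. Every weak MFE from $(0,\lambda)$ is the marginal of an element of $\Eq(0,\lambda)$, so (c) follows.\hfill\qedsymbol

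\section{A game without Markov equilibria}\label{se:example}

We now prove Theorem \ref{th:example}. In the game below, the third coordinate of the mean records a shock, and the players' anticipation of the terminal reward later erases that record. Their velocity in the second coordinate continues to depend on the shock. Different histories thus lead to the same distribution and require different actions, as in the examples of \cite{KP}.

Choose smooth functions, each with bounded derivatives of every order, as follows:
\begin{itemize}
\item $\chi:\R\to[-2,2]$, with $\chi(y)=y$ on $[-1,1]$ and $0\le\chi'<1$ outside $[-1,1]$;
\item $\psi:\R\to[-1,1]$, with $\psi(y)=\pm1$ for $\pm y\ge1$;
\item a bounded function $\iota$, with $\iota(y)=y$ for $|y|\le20$;
\item a probability density $\vartheta$ with support in $(5,6)$;
\item $K:[0,9]\to[0,1]$, with support in $(6,9)$ and $K=1$ on $[7,8]$.
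\end{itemize}
Set $w(t,y)=\vartheta(t)\psi(y)$ and
\[
\Phi(t,\overline m)=-\big(\partial_tw+\tfrac12\partial_y^2w\big)(t,\overline m_1)-\tfrac12K'''(t)\,\iota(\overline m_2).
\]
The data \eqref{eq:exampledata} have the Hamiltonian $\frac12|p|^2+x_3\Phi(t,\overline m)$, and they satisfy Assumption A.

\subsection*{Proof of Theorem \ref{th:example}}

Steps 1--3 concern case (a). Fix a weak MFE from $(0,\delta_0)$, and let $M_s=(M^1_s,M^2_s,M^3_s)$ be the mean of $\mu_s$.

\noindent\textbf{Step 1.} We compute the dynamics. Put $V=\chi(M^3_9)$. The spatially constant field
\[
q_s=(0,v_s,y_s),\qquad v_s=\E[V\,|\,\F_s],\qquad y_s=\E\Big[\int_s^9\Phi(\tau,M_\tau)\,d\tau\,\Big|\,\F_s\Big],
\]
solves \eqref{HJ}. By Lemma \ref{le:verify}, it is the optimal control. Hence $dM_s=q_sds+\gamma dB_s$, and $\mu_s$ is Gaussian with mean $M_s$ and covariance $sI$. In particular $M^1=B^1$ and $|M^2|\le18$, so $\iota(M^2)=M^2$.

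For $\tau\ge s$, we have $\E[M^2_\tau|\F_s]=M^2_s+(\tau-s)v_s$. It\^o's formula for $w$ and integration by parts for $K$ then give
\[
y_s=w(s,B^1_s)+\tfrac12K''(s)M^2_s-\tfrac12K'(s)v_s.
\]
Integrating, we get for $s\ge6$
\begin{align}\label{eq:M3}
M^3_s=\Xi+\tfrac12K'(s)M^2_s-\int_6^sK'(\tau)v_\tau\,d\tau,\qquad \Xi:=M_6^3=\int_5^6\vartheta(\tau)\psi(B^1_\tau)\,d\tau.
\end{align}
Note that $|\Xi|\le1$, and that each of the events $\{\Xi=1\}$ and $\{\Xi=-1\}$ has positive probability.

\noindent\textbf{Step 2.} We show that the equilibrium is determined on these two events. Using the c\`adl\`ag regularization of $v$, \eqref{eq:M3} gives $M^3_9-\Xi=\int_6^9K\,dv$. Recall that $\chi$ is $1$-Lipschitz, $\chi(\Xi)=\Xi$ and $0\le K\le1$. Since $\Xi$ is $\F_6$-measurable,
\[
\E|V-\Xi|^2\le\E|M^3_9-\Xi|^2\le\E|V-v_6|^2=\E|V-\Xi|^2-\E|v_6-\Xi|^2.
\]
Therefore $v_6=\Xi$, and $|\chi(M^3_9)-\chi(\Xi)|=|M^3_9-\Xi|$ a.s. Since $\chi'<1$ outside $[-1,1]$, the last identity forces $|M^3_9|\le1$, and thus $|V|\le1$. As $\E[V|\F_6]=\Xi$, we must have $V=\pm1$ on $\{\Xi=\pm1\}$. On these events, $v_s=\pm1$ for $s\ge6$, and \eqref{eq:M3} gives
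\begin{align}\label{eq:forced}
v_s=\pm1,\qquad M^2_s=M^2_6\pm(s-6),\qquad M^3_s=0,\qquad\text{for } s\in[7,8].
\end{align}

\noindent\textbf{Step 3.} Suppose the equilibrium is fully Markov, with a feedback $\alpha$ that we may truncate to be bounded. Conditioning on $\F_s$ gives $v_s=\langle\mu_s,\alpha_2(s,\cdot,\mu_s)\rangle$ for a.e.\ $s$. Since $\mu_s$ is determined by $(s,M_s)$, there is a Borel function $a$ with
\begin{align}\label{eq:function}
v_s=a(s,M_s)\quad\text{a.s., for a.e. } s.
\end{align}
Fix such a time $s\in(7,8)$, and define the disjoint sets
\[
C_\pm=\{(y_1,y_2)\in\R^2:a(s,y_1,y_2,0)=\pm1\}.
\]
By \eqref{eq:forced}, we have $(B^1_s,M^2_s)\in C_\pm$ a.s.\ on $\{\Xi=\pm1\}$. We will show that each of $C_+$ and $C_-$ has full Lebesgue measure in $\R\times(-2,2)$, which is impossible.

Let $e(\tau)=(1-|2\tau/5-1|)^+$ be the tent function on $[0,5]$. On $[0,6]$, write $B^1=b+\zeta e$, where $\zeta=B^1_{5/2}-\frac12B^1_5$. Put $\Delta=B^1_s-B^1_6$. Then $b$, $\zeta$ and $\Delta$ are independent, and the last two are nondegenerate Gaussian variables. The shock $\Xi$ is a function of $b$.

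For $\tau\le6$, we have $v_\tau=\E[\Xi|\F_\tau]$. For $\tau\in[5,6]$ this is a function of $b$. For $\tau\le5$ it equals $F(\tau,B^1_\tau)$, where
\[
F(\tau,y)=\int_5^6\vartheta(\tau')\,\E\psi(y+B^1_{\tau'-\tau})\,d\tau'.
\]
This function is uniformly Lipschitz in $y$, and it tends to $\pm1$ as $y\to\pm\infty$. On $\{\Xi=1\}$, we thus have
\[
M^2_s=\Gamma_b(\zeta):=\int_0^5F\big(\tau,b_\tau+\zeta e(\tau)\big)\,d\tau+c(b),\qquad c(b)=\int_5^6v_\tau\,d\tau+(s-6).
\]
Since $|c(b)|\le3$, the Lipschitz function $\Gamma_b$ has a range containing $(-2,2)$.

By Fubini's theorem, there is a path $b$ with $\Xi=1$ such that, for Lebesgue-a.e.\ $\Delta$, we have $(b_6+\Delta,\Gamma_b(\zeta))\in C_+$ for Lebesgue-a.e.\ $\zeta$. A Lipschitz function maps null sets to null sets. So for a.e.\ $y_1$, the section of $C_+$ at $y_1$ contains almost all of $(-2,2)$. The same argument applies to $C_-$. This contradiction proves (a).

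\noindent\textbf{Step 4.} For (b), let $\gamma=0$, and suppose a family satisfies condition (1) of Definition \ref{def:MPE}. Consider its equilibria started at time $6$ from the Dirac masses at $(0,y,\pm1)$, where $|y|\le4$. The function $w$ vanishes after time $6$, and $|M^2|\le10$. Steps 1 and 2 therefore apply, with the constant $\Xi=\pm1$. For $s\in[7,8]$, they show that $v_s=\pm1$, and that $\mu_s$ is Gaussian with covariance $(s-6)I$ and mean $(0,y\pm(s-6),0)$.

The feedback is common to all these equilibria, so \eqref{eq:function} holds for all of them with a single Borel function $a$. For each $|y|\le4$, this means
\[
a\big(s,0,y\pm(s-6),0\big)=\pm1\quad\text{for a.e. } s\in(7,8).
\]
By Fubini's theorem, $a(s,0,y_2,0)$ equals both $1$ and $-1$ for a.e.\ $(s,y_2)\in(7,8)\times(-2,2)$. This is again a contradiction.\hfill\qedsymbol

\end{document}
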